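# The systematic error in stochastic homogenization to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gloria and Otto bounded the error made when the homogenized matrix of an i.i.d. elliptic operator on $\mathbb Z^d$ is computed from the corrector with mass $1/T$. We prove that this error has a complete asymptotic expansion in powers of $T^{-1/2}$ and $\log T$, for all $d\ge2$ and at any ellipticity contrast. We compute the first singular coefficient and show that it is nonzero for nondegenerate random conductances. This gives extrapolation formulas of arbitrarily high order, and the exact long-time tail of the velocity autocorrelation. The same method proves the Bourgain–Spencer conjecture for symmetric i.i.d. coefficients on the lattice.

## 1. Introduction

### 1.1 Setting

Let $d\ge2$, and let $A(x)$, $x\in\mathbb Z^d$, be i.i.d. real symmetric matrices with $0<\alpha\le A(x)\le\beta$. The *conductance model* of [GO12] is the case $A(x)=\operatorname{diag}(a_1(x),\dots,a_d(x))$ with i.i.d. entries. Let $\nabla$ be the forward difference gradient, $\nabla^*$ its $\ell^2$-adjoint, and $L=\nabla^*A\nabla$.

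For $\xi\in\mathbb R^d$ and $\lambda>0$, let $\phi_\lambda$ be the stationary solution of
$$\lambda\phi_\lambda+\nabla^*A(\xi+\nabla\phi_\lambda)=0 .$$
Let $\nabla\phi$ be the stationary, mean-zero gradient of the corrector, which solves the same equation with $\lambda=0$. The homogenized matrix is given by $\bar A\xi=\mathbb E[A(\xi+\nabla\phi)]$, and $\alpha\le\bar A\le\beta$. With $T=1/\lambda$, define symmetric matrices $A_T$ and $D(\lambda)$ by
$$\xi\cdot A_T\xi=\mathbb E[(\xi+\nabla\phi_\lambda)\cdot A(\xi+\nabla\phi_\lambda)],\qquad D(\lambda)\xi=\mathbb E[A(\xi+\nabla\phi_\lambda)].$$

Let $\nu_\xi$ be the spectral measure of $L$, acting on square-integrable stationary fields, at the vector $\nabla^*A\xi$. It is standard (see [GM]) that $\int s^{-1}d\nu_\xi<\infty$, that $D(0+)=\bar A$, and that
$$\xi\cdot D(\lambda)\xi=\xi\cdot\mathbb E[A]\xi-\int\frac{d\nu_\xi(s)}{\lambda+s},\qquad A_T=D(\lambda)-\lambda D'(\lambda).\tag{1.1}$$
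The function $C_\xi(t)=\int e^{-ts}d\nu_\xi(s)$ is, in the conductance model, minus the velocity autocorrelation of the random walk.

### 1.2 Previous results

The main theorem of [GO12] bounds $|A_T-\bar A|$ by a constant times
$$T^{-1}\log^qT\ \ (d=2),\qquad T^{-3/2}\ \ (d=3),\qquad T^{-2}\log T\ \ (d=4),\qquad T^{-2}\ \ (d>4).$$

Gloria, Neukamm and Otto [GNO] proved $C_\xi(t)\lesssim t^{-d/2-1}$ and $\nu_\xi([0,s])\lesssim s^{d/2+1}$. This removes the logarithm for $d=2$. It also gives the rate $T^{-d/2}$ for higher-order approximations of Richardson type, introduced in this context in [GM]. Continuum versions are in [GO15, GO17].

To my knowledge these upper bounds are the best known results at general contrast. The scaling in the limit of vanishing contrast was identified in [GO11]. The exact tail $C_\xi(t)\sim ct^{-d/2-1}$ was predicted by the mode-coupling theory of Ernst, Machta, Dorfman and van Beijeren [EMDB].

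### 1.3 New results

Let $\Xi_\xi=(A-\bar A)(\xi+\nabla\phi)$ be the homogenization commutator of [DGO]. Define a $d\times d$ covariance matrix $Q_\xi$ and a symmetric matrix $M\ge0$ by
$$Q_\xi=\lim_{R\to\infty}R^{-d}\operatorname{Cov}\Big(\sum_{x\in[0,R)^d}\Xi_\xi(x)\Big),\qquad \xi\cdot M\xi=\frac{\operatorname{tr}(\bar A^{-1}Q_\xi)}{2(4\pi)^{d/2}\sqrt{\det\bar A}} .$$
The existence of the limit, known from [DGO] for conductances, is reproved below. Put
$$r_d(T)=\begin{cases}T^{-1},&d=2,\\ (\frac d2-1)\Gamma(-\frac d2)\,T^{-d/2},&d\text{ odd},\\ \frac{(-1)^{d/2}(d/2-1)}{(d/2)!}\,T^{-d/2}\log T,&d\ge4\text{ even}.\end{cases}$$
An expansion $f\sim\sum\cdots$ means that, for every $N$, the terms with power at most $N$ of the small parameter approximate $f$ up to an error of order $N$.

**Theorem 1.** There are matrices $E_i$ and matrix-valued polynomials $P_a$ of degree at most $a-d+1$ such that, as $T\to\infty$,
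$$A_T-\bar A\ \sim\ M\,r_d(T)+\sum_{i\ge2}E_iT^{-i}+\sum_{a\ge d+2}T^{-a/2}P_a(\log T).\tag{1.2}$$
Here $a$ runs over integers, and only over even integers if $d$ is even. In the conductance model, $\bar A=\bar a\,\mathrm{Id}$ and $M=M_0\,\mathrm{Id}$, with
$$M_0\ \ge\ \Big(\frac\alpha\beta\Big)^4\frac{\operatorname{Var}(a_1(0))}{2\bar a\,(4\pi\bar a)^{d/2}} .\tag{1.3}$$

In particular,
$$A_T-\bar A=\begin{cases}MT^{-1}+O(T^{-2}\log^3T),&d=2,\\ \frac{2\sqrt\pi}{3}MT^{-3/2}+E_2T^{-2}+O(T^{-5/2}\log^3T),&d=3,\\ \frac12MT^{-2}\log T+E_2T^{-2}+O(T^{-3}\log^3T),&d=4.\end{cases}$$
For $d>4$ the leading term is $E_2T^{-2}$, where $\xi\cdot E_2\xi=\int s^{-3}d\nu_\xi$ by (1.1) and monotone convergence.

**Corollary 2.**

(a) Let $(\mathsf Sf)(T)=f(4T)$. For every integer $N\ge1$,
$$\prod_{a=2}^{2N}\Big(\frac{2^a\mathsf S-1}{2^a-1}\Big)^{a}A_T=\bar A+O(T^{-N}).$$

(b) There are polynomials $P_{a,\xi}$ such that, as $t\to\infty$,
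$$C_\xi(t)\sim(\xi\cdot M\xi)\,t^{-d/2-1}+\sum_{a\ge d+2}t^{-a/2-1}P_{a,\xi}(\log t).$$
Moreover, $s^{-d/2-1}\nu_\xi([0,s])\to\xi\cdot M\xi/\Gamma(\frac d2+2)$ as $s\downarrow0$.

By (a), a finite combination of the matrices $A_{4^jT}$, with weights independent of the law, improves the rate $T^{-d/2}$ to any prescribed power.

The method also treats nonzero wave numbers. Let $\nabla_k=e^{-ik\cdot x}\nabla e^{ik\cdot x}$ and $g(k)=(e^{ik_j}-1)_{j\le d}$. For $\lambda>0$ and $\xi\in\mathbb C^d$, the Lax–Milgram lemma gives a unique stationary, square-integrable, mean-zero field $\varphi$ for which $\lambda\varphi+\nabla_k^*A(\xi+\nabla_k\varphi)$ is deterministic. Set
$$B(\lambda,k)\xi=\mathbb E[A(\xi+\nabla_k\varphi)].$$
Then $B(\lambda,0)=D(\lambda)$, and $\mathbb E(\lambda+L)^{-1}$ has Fourier symbol $(\lambda+g^*Bg)^{-1}$; see [CN].

Bourgain [Bo] and Kim–Lemm [KL] studied this symbol at small contrast $\varepsilon$ and obtained the regularity $C^{2d-C\varepsilon}$ for $d\ge3$. See [DLP] for extensions. The Bourgain–Spencer conjecture [DGL] asserts regularity $C^{2d-\eta}$ for every $\eta>0$, at any contrast. At general contrast, Duerinckx [Du] reached order $d-\eta$ for averaged solutions in a Gaussian continuum model. For recent estimates on averaged lattice Green functions, see [CD].

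**Theorem 3.** For every $\eta\in(0,1)$,
$$\sup_{\lambda>0}\|B(\lambda,\cdot)\|_{C^{2d-\eta}(\mathbb T^d)}<\infty,$$
and $B(\lambda,\cdot)$ converges in $C^{2d-\eta}(\mathbb T^d)$ as $\lambda\downarrow0$.

This proves the conjecture for symmetric i.i.d. lattice coefficients. We do not treat its continuum version.

### 1.4 Method and tools

We truncate the homogenized propagator at a length $\ell$ and follow the cumulants of the resulting T-matrix as $\ell$ grows. They satisfy a closed hierarchy of Polchinski type [Po]. The use of flow equations for cumulants is borrowed from Duch's work on singular SPDEs [Dc].

A Meyers estimate combined with concentration, as in [NS, CN], gives a gain $\ell^{-\delta n}$ for the $n$th cumulant. Each pass through the hierarchy then gains a further factor $\ell^{-\delta}$. This resembles the exponent bootstraps of [AKM, GO15], but here the iteration can be continued indefinitely.

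No quantitative homogenization theorem is used. Besides classical analysis, we need the following inequality [BBLM, Theorem 1].

**(Conc)** Let $X$ be a real function of finitely many independent variables, and let $X^{(u)}$ be obtained by resampling the $u$th variable. If $\sum_u|X-X^{(u)}|^2\le v$ almost surely, then $\|X-\mathbb EX\|_{L^n}\le C\sqrt{nv}$ for all integers $n\ge2$.

Constants may depend on $d,\alpha,\beta$, on $\varepsilon$, and on the orders of cumulants, derivatives and expansions. They never depend on $\ell$ or on the mass.

## 2. The truncated T-matrix

Put $b=A-\bar A$ and $\bar L=\nabla^*\bar A\nabla$. We write $\lambda=m^2$, and a dot denotes $\ell\partial_\ell$. For $\ell\ge1$ and $m\in\mathbb R$, define
$$K=K_{\ell,m}=\int_0^{\ell^2}\nabla e^{-s(m^2+\bar L)}\nabla^*\,ds,\qquad H=\dot K .$$
The symbol of a convolution operator is defined by $K(e^{ik\cdot x}v)=e^{ik\cdot x}\hat K(k)v$. With $\omega(k)=g(-k)^T\bar Ag(k)$,
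$$\hat K=g(k)g(-k)^T\int_0^{\ell^2}e^{-s(m^2+\omega(k))}ds,\qquad \hat H=2\ell^2g(k)g(-k)^Te^{-\ell^2(m^2+\omega(k))}.$$
Both symbols are entire in $(k,m)$ and vanish at $k=0$. For real $m$ we have $0\le\bar A^{1/2}K\bar A^{1/2}\le1$.

For $k\in[-\pi,\pi]^d$ and real $|\zeta|\le1$, we have $\operatorname{Re}\omega(k+i\zeta)\ge c|k|^2-C|\zeta|^2$. Also $(|k|^2+\ell^{-2})\int_0^{\ell^2}e^{-cs|k|^2}ds\le C$. Hence
$$|\hat K|\le C\qquad\text{when }|\operatorname{Im}(k,m)|\le1/\ell.\tag{2.1}$$

Define
$$U=(1+Kb)^{-1},\qquad V=bU.$$
The next lemma is deterministic. It holds for every field $\alpha\le A\le\beta$, with $\bar A$ held fixed.

**Lemma 4.** There is $p\in(2,4]$, with $\delta:=d(1-2/p)\le\frac12$, such that:

(a) For real $m$, $\|U\|_{\ell^2\to\ell^2}+\|U\|_{\ell^p\to\ell^p}\le C$.

(b) For $|\operatorname{Im}m|<c/\ell$, the kernel of $U$ is holomorphic in $m$, and $|U(x,x')|\le Ce^{-c|x-x'|/\ell}$.

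(c) If primes refer to a second coefficient field, then
$$V-V'=U^T(A-A')U',\qquad U'-U=U'K(A-A')U.\tag{2.2}$$

(d) $\dot V=-VHV$.

*Proof.* We use the series of Eyre and Milton [EM]. Set
$$\tilde A=\bar A^{-1/2}A\bar A^{-1/2},\qquad \theta=(\tilde A-1)(\tilde A+1)^{-1},\qquad \Pi=2\bar A^{1/2}K\bar A^{1/2}-1.$$
Then $|\theta(x)|\le\rho:=\frac{\beta-\alpha}{\beta+\alpha}<1$, and
$$\bar A^{1/2}(1+Kb)\bar A^{-1/2}=(1+\Pi\theta)\,\frac{1+\tilde A}{2}.\tag{2.3}$$
For real $m$, $\|\Pi\|_{\ell^2\to\ell^2}\le1$. The Neumann series therefore gives the $\ell^2$ bound.

On $[-\pi,\pi]^d$,
$$\big|\partial_k^\gamma\big(g(k)g(-k)^Te^{-s\omega(k)}\big)\big|\le C|k|^{2-|\gamma|}e^{-cs|k|^2},$$
so $|\partial_k^\gamma\hat K|\le C|k|^{-|\gamma|}$. Mikhlin's multiplier theorem gives $\|\Pi\|_{\ell^4\to\ell^4}\le C$. By Riesz–Thorin, $\rho\|\Pi\|_{\ell^p\to\ell^p}\le\frac{1+\rho}2$ for $p$ close to $2$. This proves (a).

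Conjugation by the weight $e^{\zeta\cdot x}$ leaves $\theta$ unchanged and shifts the argument of $\hat\Pi$ by $i\zeta$. By (2.1) and Cauchy's estimate, the conjugate of $\Pi$ has $\ell^2$ norm at most $1+C\ell(|\zeta|+|\operatorname{Im}m|)$ when $\ell(|\zeta|+|\operatorname{Im}m|)$ is small. Thus the conjugated Neumann series converges uniformly for $|\zeta|,|\operatorname{Im}m|\le c/\ell$. This proves (b).

Finally, $K$ and $b$ are symmetric, so $V=U^Tb$. Parts (c) and (d) follow from the resolvent identity. ∎

Let $\mathcal H$ be the Hilbert space of stationary $\mathbb C^d$-valued fields with finite second moment. The shifts are commuting unitaries on $\mathcal H$. Hence a convolution operator acts on $\mathcal H$ with norm at most the supremum of its symbol. By (2.3), $1+Kb$ has a uniformly bounded inverse on $\mathcal H$. By Lemma 4(b), this inverse is given by the kernel $U$. In particular, $V$ can be applied to a constant field $\xi$.

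**Lemma 5.** As $\ell\to\infty$, $V_{\ell,0}\,\xi\to\Xi_\xi$ in $\mathcal H$. For $m>0$, $\mathbb E[V_{\ell,m}\xi]\to(D(m^2)-\bar A)\xi$.

*Proof.* The corrector equation gives $\nabla\nabla^*\Xi_\xi=-\bar L\nabla\phi$. Therefore
$$(1+K_{\ell,0}b)(\xi+\nabla\phi)=\xi+e^{-\ell^2\bar L}\nabla\phi.$$
The last term tends to $\mathbb E\nabla\phi=0$ in $\mathcal H$, by the spectral theorem and ergodicity. Thus $U\xi\to\xi+\nabla\phi$.

For $m>0$, $K_{\ell,m}$ converges in norm to $K_{\infty,m}=\nabla(m^2+\bar L)^{-1}\nabla^*$. The equation for $\phi_\lambda$ reads $(m^2+\bar L)\phi_\lambda=-\nabla^*b(\xi+\nabla\phi_\lambda)$. Hence $(1+K_{\infty,m}b)(\xi+\nabla\phi_\lambda)=\xi$, and $U\xi\to\xi+\nabla\phi_\lambda$. ∎

## 3. Cumulants and their flow

For $\mathbf x=(x_1,\dots,x_{2n})$, consider the joint cumulant
$$\kappa_n(\mathbf x)=\operatorname{cum}\big(V(x_1,x_2),\dots,V(x_{2n-1},x_{2n})\big).$$
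It is translation invariant and is a tensor with one index for each point. For $\mathbf k=(k_1,\dots,k_{2n})\in(\mathbb R^d)^{2n}$ with $\sum k_j=0$, set
$$\Phi_n(\ell;\mathbf k,m)=\sum_{\mathbf x:\,x_1=0}\kappa_n(\mathbf x)e^{i\mathbf k\cdot\mathbf x}.$$
Pinning any other point gives the same value. Let $Y_n$ be the vector space of these pairs $w=(\mathbf k,m)$. For $n=1$ we identify $(-k,k)$ with $k$, so that $\Phi_1$ is the symbol of $\mathbb EV$.

The *rescaling* of a function $f(\ell;w)$ is the function $(\ell,y)\mapsto f(\ell;y/\ell)$. The last coordinate of $y$ is called $\mu$. We write
$$G_n,\quad S_n,\quad h\qquad\text{for the rescalings of}\qquad\Phi_n,\quad\dot\Phi_n,\quad\hat H.$$
The dot is always taken at fixed $w$. Thus
$$G_n(\ell,y)=G_n(1,y/\ell)+\mathcal JS_n(\ell,y),\qquad \mathcal Jf(\ell,y):=\int_1^\ell f(r,ry/\ell)\,\frac{dr}r.\tag{3.1}$$

We use two classes of functions of $\ell\ge1$ and $y$, smooth in $y$. For $s\in\mathbb R$, write

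- $f\in\mathcal U^s$ if for all $\gamma$ and $\varepsilon>0$ there is $C$ with $|\partial_y^\gamma f|\le C\ell^{-s+\varepsilon}$;
- $f\in\mathcal T^s$ if for all $\gamma$ and $\varepsilon>0$ there is $C$ with $|\partial_y^\gamma f|\le C\ell^{-s+\varepsilon}(1+|y|)^C$.

Exponents add under products. Both classes are preserved by linear substitutions in $y$. We also use the interpolation inequality, on unit balls,
$$\|\partial^\gamma f\|_{\infty}\le C\|f\|_\infty^{1-|\gamma|/N}\|f\|_{C^N}^{|\gamma|/N},\qquad|\gamma|\le N.\tag{3.2}$$

Finally, put
$$\sigma(n,N)=\delta(n+N)-d(n-1).$$
If $n_1+n_2=n+1$, then
$$d+\sigma(n+1,N)=\sigma(n_1,N)+\sigma(n_2,0)=\sigma(n,N+1).\tag{3.3}$$

### 3.1 The initial estimate

**Lemma 6.** $G_1\in\mathcal U^0$, and $G_n\in\mathcal U^{\sigma(n,0)}$ for $n\ge2$.

*Proof. Step 1: locality.* Let $\Delta$ be the diameter of $\mathbf x$. We claim that, for $|\operatorname{Im}m|<c/\ell$,
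$$|\kappa_n(\mathbf x)|\le C\ell^de^{-c\Delta/\ell}.\tag{3.4}$$
If $|x_{2j-1}-x_{2j}|\ge\Delta/4$ for some $j$, this follows from Lemma 4(b).

Otherwise the points $x_{2j-1}$ have diameter at least $\Delta/2$. They split into two nonempty groups at distance at least $\Delta/(2n)$. In the $j$th argument of the cumulant, replace $A$ by $\alpha\,\mathrm{Id}$ outside the ball of radius $\Delta/(5n)$ around $x_{2j-1}$. By (2.2) and Lemma 4(b), this changes that argument by at most $C\ell^de^{-c\Delta/\ell}$. The two groups are now independent, so the modified cumulant vanishes. All arguments are bounded, and (3.4) follows.

Consequently $G_n(\ell,\cdot)$ is holomorphic and bounded by $C\ell^{2nd}$ in a strip of width independent of $\ell$. Cauchy's estimate gives
$$|\partial_y^\gamma G_n|\le C_\gamma\ell^{2nd}\qquad\text{for all }\gamma.\tag{3.5}$$

*Step 2: concentration.* From now on $m$ is real. Let $f,f'$ be deterministic, finitely supported vector fields, and let $X=\sum_xf(x)^T(Vf')(x)$. Resample $A(u)$. The second identity in (2.2) and the $\ell^2$ bounds give $|(U^{(u)}f')(u)|\le C|(Uf')(u)|$. The first identity then gives
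$$\sum_u|X-X^{(u)}|^2\le C\sum_u|Uf(u)|^2|Uf'(u)|^2\le C\|Uf\|_4^2\|Uf'\|_4^2\le C\|f\|_p^2\|f'\|_p^2 .$$
The last step uses $\|\cdot\|_4\le\|\cdot\|_p$ and Lemma 4(a).

Freeze $A$ outside a large ball, apply (Conc) to the real and imaginary parts of $X$, and let the ball grow. We obtain
$$\|X-\mathbb EX\|_{L^n}\le C\|f\|_p\|f'\|_p.\tag{3.6}$$

*Step 3: conclusion.* Let $n\ge2$. Partition $\mathbb Z^d$ into cubes of side $\lceil\ell\rceil$, and let $\Box_1$ be the cube containing $0$. Translation invariance and multilinearity give
$$\Phi_n=|\Box_1|^{-1}\sum_{\Box_2,\dots,\Box_{2n}}\operatorname{cum}(X_1,\dots,X_n),$$
where
$$X_j=\sum_{x\in\Box_{2j-1},\ x'\in\Box_{2j}}e^{ik_{2j-1}\cdot x+ik_{2j}\cdot x'}V(x,x').$$
A cumulant of order $n\ge2$ is bounded by $C\prod_j\|X_j-\mathbb EX_j\|_{L^n}$. By (3.6), each summand is therefore at most $C\ell^{2dn/p}$.

By (3.4), the tuples containing a cube at distance more than $\ell^{1+\varepsilon}$ from $0$ contribute $O(\ell^{-N})$ for every $N$. There are at most $C\ell^{2nd\varepsilon}$ other tuples. Since $2dn/p-d=-\sigma(n,0)$, this is the required bound on $\sup_y|G_n|$.

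For $n=1$, Lemma 4(a) gives $|G_1|\le C$. In both cases the bounds on derivatives follow from (3.5) and (3.2) with $N$ large. ∎

### 3.2 The hierarchy

For a family $Z_S=(Z_i)_{i\in S}$, the product formula for cumulants is
$$\operatorname{cum}(XX',Z_S)=\operatorname{cum}(X,X',Z_S)+\sum_{I\sqcup I'=S}\operatorname{cum}(X,Z_I)\operatorname{cum}(X',Z_{I'}).$$
Differentiate $\kappa_n$ using Lemma 4(d), apply this formula, and take Fourier transforms. All sums converge absolutely and locally uniformly in $\ell$, by (3.4) and the exponential decay of the kernel of $H$. The result is
$$\begin{aligned}\dot\Phi_n(\mathbf k)=&-\sum_{j=1}^n\int_{[-\pi,\pi]^d}\hat H(q)\,\Phi_{n+1}(k_{2j-1},q,-q,k_{2j},\mathbf k_{[n]\setminus j})\,\frac{dq}{(2\pi)^d}\\&-\sum_{j=1}^n\ \sum_{I\sqcup I'=[n]\setminus j}\Phi_{|I|+1}(k_{2j-1},q,\mathbf k_I)\,\hat H(q)\,\Phi_{|I'|+1}(-q,k_{2j},\mathbf k_{I'}).\end{aligned}\tag{3.7}$$
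Here $\mathbf k_I$ lists the pairs $(k_{2i-1},k_{2i})$ with $i\in I$. In the second line, $q$ equals $k_{2j}$ plus the sum of the entries of $\mathbf k_{I'}$. The two indices of $\hat H$ are contracted with those attached to $q$ and $-q$. Every factor has the same $\ell$ and $m$.

We call the first line the *loop term*, and the summands of the second line *tree terms*. After rescaling,
$$S_n=-\ell^{-d}\mathcal LG_{n+1}-\sum G_{n_1}(\ell,y_1)\,h(\ell,y_0)\,G_{n_2}(\ell,y_2).\tag{3.8}$$
The sum is finite, $n_1+n_2=n+1$, and $y_0,y_1,y_2$ are linear functions of $y$. If $n_i=1$, then $y_i=y_0$. The operator $\mathcal L$ has the form
$$\mathcal Lf(\ell,y)=\sum_{j=1}^n\int_{[-\pi\ell,\pi\ell]^d}h(\ell,q,\mu)\,f(\ell,\iota_j(y,q))\,\frac{dq}{(2\pi)^d},$$
with linear maps $\iota_j$.

We record the properties of $h$. It is $2\pi\ell$-periodic in $q$, and $h=e^{-\mu^2}h^\circ(\ell,q)$. For every $N\ge0$ and $q\in[-\pi\ell,\pi\ell]^d$,
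$$\Big|\partial_q^\gamma\Big(h^\circ-\sum_{j<N}\ell^{-j}h_j\Big)\Big|\le C\ell^{-N}e^{-c|q|^2},\qquad h_0(q)=2qq^Te^{-q\cdot\bar Aq}.\tag{3.9}$$
Each $h_j$ is a polynomial times $e^{-q\cdot\bar Aq}$, and $h_j(-q)=(-1)^jh_j(q)$.

To see this, apply Taylor's formula in $t=1/\ell$. The function $g(tq)/t$ is smooth, and its derivatives are polynomially bounded in $q$. We have $\omega(tq)/t^2\ge c|q|^2$ for $tq\in[-\pi,\pi]^d$. Finally, $h^\circ$ is invariant under $(t,q)\mapsto(-t,-q)$.

In particular $h\in\mathcal U^0$, and $\mathcal L$ preserves each class $\mathcal U^s$ and $\mathcal T^s$.

## 4. Bounds on the cumulants

**Lemma 7.** $G_1\in\mathcal T^\delta$, and $G_1h,\ hG_1\in\mathcal U^\delta$.

*Proof.* Write (3.7) for $n=1$ as
$$\dot\Phi_1=\mathcal E-\Phi_1\hat H\Phi_1,\tag{4.1}$$
where $\mathcal E$ is the loop term. By Lemma 6, its rescaling is in $\mathcal U^{2\delta}$. Hence $|\mathcal E|\le C\ell^{-\delta}$ and $|\partial_w\mathcal E|\le C\ell^{1-\delta}$.

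At $w=0$ we have $\hat H=0$. Also $\Phi_1(\ell;0)\to0$, by Lemma 5 and $\mathbb E\Xi_\xi=0$. Integrating (4.1) from infinity gives $|\Phi_1(\ell;0)|\le C\ell^{-\delta}$.

Now integrate the difference of (4.1) at $w$ and at $0$, starting from $\ell=1$. Since $\Phi_1$ is bounded and $\Phi_1(1;\cdot)$ is Lipschitz,
$$|\Phi_1(\ell;w)|\le C\ell^{-\delta}(1+\ell|w|)+C\int_1^\ell|\hat H(r;w)|\,|\Phi_1(r;w)|\,\frac{dr}r.$$
The formula for $\hat H$ gives $\int_1^\infty|\hat H|\,dr/r\le C$ and $|\hat H(r;w)|\le Cr|w|$. Gronwall's lemma yields
$$|\Phi_1(\ell;w)|\le C\ell^{-\delta}(1+\ell|w|)^2.$$
Together with $G_1\in\mathcal U^0$ and (3.2), this proves $G_1\in\mathcal T^\delta$.

The products with $h$ are periodic in the momentum. On the fundamental cube, the Gaussian decay of $h$ absorbs all polynomial weights. ∎

**Proposition 8.** $G_n\in\mathcal U^0$ for all $n$. Moreover, $S_2\in\mathcal U^\delta$.

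*Proof.* Let $s(n,N)=\min\{0,\sigma(n,N)\}$. We prove by induction on $N$ that $G_n\in\mathcal U^{s(n,N)}$ for all $n\ge2$. Lemma 6 is the case $N=0$. Assume the claim for $N$, and consider the terms of (3.8).

- The loop term has exponent $d+s(n+1,N)\ge s(n,N+1)$, by (3.3).
- A tree term with a factor $G_1$ has exponent $\delta+s(n,N)\ge s(n,N+1)$, by Lemma 7.
- A tree term with $n_1,n_2\ge2$ has exponent $s(n_1,N)+s(n_2,N)$. If both summands vanish, this is at least $s(n,N+1)$. Otherwise we may assume $s(n_1,N)=\sigma(n_1,N)$. Since $s(n_2,N)\ge\sigma(n_2,0)$, the sum is at least $\sigma(n,N+1)$, by (3.3).

Thus $S_n\in\mathcal U^{s(n,N+1)}$. The operator $\mathcal J$ preserves $\mathcal U^s$ for $s\le0$, and $G_n(1,y/\ell)\in\mathcal U^0$. So (3.1) closes the induction.

For fixed $n$, $s(n,N)=0$ when $N$ is large. Finally, every tree term of $S_2$ contains a factor $G_1$. Hence $S_2\in\mathcal U^\delta$, by Lemma 7. ∎

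It follows that $\Phi_2(\ell;\cdot)$ converges uniformly to a bounded continuous function $\Phi_2(\infty;\cdot)$. Regard tensors as multilinear forms. Since $V$ is symmetric, the spectral density matrix of the stationary field $V_{\ell,0}\xi$ has entries
$$\Phi_2(\ell;(0,q,-q,0),0)[\xi,e_i,e_j,\xi].$$
By Lemma 5, the covariances of this field converge to those of $\Xi_\xi$. So the uniform limit is a continuous spectral density for $\Xi_\xi$. By Fejér's theorem, $Q_\xi$ exists and
$$(Q_\xi)_{ij}=\Phi_2(\infty;0)[\xi,e_i,e_j,\xi].\tag{4.2}$$

## 5. Expansion of the cumulants

Let $j,l\ge0$ be integers. A *term of type $(j,l)$* is a function
$$\ell^{-j}(\log\ell)^lF(y),$$
where $F$ is smooth with polynomially bounded derivatives, and
$$F(-y)=(-1)^jF(y),\qquad\text{unless $d$ is odd and }j\ge d.\tag{5.1}$$
Such a term belongs to $\mathcal T^j$. Products of terms are terms, and their types add. Linear substitutions in $y$ preserve types. The function $\ell^{-d}$ has type $(d,0)$, and $(y/\ell)^\gamma$ has type $(|\gamma|,0)$.

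For $s\in\mathbb R$ and $e\in\mathbb Z$, let $\mathcal A_e^s$ consist of the functions $P+R$, where $R\in\mathcal T^s$ and $P$ is a finite sum of terms with $l\le j+e$.

**Lemma 9.**

(a) Let $f\in\mathcal A^s_e\cap\mathcal T^t$ and $f'\in\mathcal A^{s'}_{e'}\cap\mathcal T^{t'}$, with $t\le s$ and $t'\le s'$. Then $ff'\in\mathcal A_{e+e'}^{\min\{s+t',\,s'+t\}}$.

(b) Multiplication by $h$, and the operators $\mathcal L$ and $e^{\mu^2}\mathcal L$, preserve $\mathcal A_e^s$. Multiplication by $\ell^{-d}$ maps $\mathcal A_e^s$ into $\mathcal A_{e-d}^{s+d}$.

(c) If $f\in\mathcal A^s_e$, then $\mathcal Jf$ is a polynomial in $y/\ell$ plus an element of $\mathcal A^s_{e+1}$.

*Proof.* (a) Write $f=P+R$ and $f'=P'+R'$. Then $P\in\mathcal T^t$, and $ff'=PP'+PR'+Rf'$.

(b) By (3.9), $h-e^{-\mu^2}\sum_{j<N}\ell^{-j}h_j$ satisfies the $\mathcal T^N$ bounds on the fundamental cube. Outside the cube its derivatives are bounded, and $1\le\ell^{-N}|q|^N$. So it belongs to $\mathcal T^N$ for every $N$. This gives the claim about multiplication by $h$.

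The operators $\mathcal L$ and $e^{\mu^2}\mathcal L$ preserve $\mathcal T^s$. To apply them to a term, insert (3.9) and extend the integrals to $\mathbb R^d$. The extension costs an error that lies in every $\mathcal T^N$. The substitution $q\mapsto-q$ shows that (5.1) is preserved. The last assertion of (b) is immediate.

(c) First let $f\in\mathcal T^s$. Choose an integer $N>\max\{s,0\}$, and write Taylor's formula as
$$f(r,y)=\sum_{|\gamma|<N}c_\gamma(r)y^\gamma+R(r,y).$$
Then $|c_\gamma(r)|\le Cr^{-s+\varepsilon}$. For every $\gamma$ and $0<t\le1$,
$$|\partial_y^\gamma[R(r,ty)]|\le Ct^Nr^{-s+\varepsilon}(1+|y|)^C.\tag{5.2}$$
Hence $\mathcal JR\in\mathcal T^s$. Each monomial contributes
$$(y/\ell)^\gamma\int_1^\ell c_\gamma(r)r^{|\gamma|}\,\frac{dr}r .$$
If $|\gamma|\ge s$, this lies in $\mathcal T^s$. If $|\gamma|<s$, write $\int_1^\ell=\int_1^\infty-\int_\ell^\infty$. We get a constant times $(y/\ell)^\gamma$, plus an element of $\mathcal T^s$.

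Next let $f(r,y)=r^{-j}(\log r)^lF(y)$ be a term. Choose $N>\max\{s,j\}$ and write $F=\sum_{|\gamma|<N}c_\gamma y^\gamma+R$. The monomials and $R$ inherit any parity that $F$ has. A monomial contributes
$$c_\gamma(y/\ell)^\gamma\int_1^\ell r^{|\gamma|-j}(\log r)^l\,\frac{dr}r.$$
This is a constant times $(y/\ell)^\gamma$, plus terms of types $(j,l')$ with $l'\le l+1$. The remainder contributes
$$\ell^{-j}\Big(\int_0^1-\int_0^{1/\ell}\Big)t^{-j}(\log\ell+\log t)^lR(ty)\,\frac{dt}t.$$
As in (5.2), the $y$-derivatives of $R(ty)$ are $O(t^N(1+|y|)^C)$. So the first integral gives terms of types $(j,l')$ with $l'\le l$, and the second gives an element of $\mathcal T^N$. ∎

**Proposition 10.** $G_n\in\mathcal A^s_{n-2}$ for all $n\ge1$ and all $s$.

*Proof.* By Lemmas 6 and 7, $G_n\in\mathcal T^{\sigma(n,0)}$ for all $n\ge1$; note that $\sigma(1,0)=\delta$. This is the case $N=0$ of the claim
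$$G_n\in\mathcal A_{n-2}^{\sigma(n,N)}\qquad\text{for all }n\ge1.$$

Assume the claim for $N$. By Lemma 9(b) and (3.3), the loop term of $S_n$ lies in $\mathcal A^{\sigma(n,N+1)}_{n-1-d}$. By Lemma 9(a), applied with $t=\sigma(n_1,0)$ and $t'=\sigma(n_2,0)$, and by Lemma 9(b), each tree term lies in $\mathcal A_{n-3}^{\sigma(n,N+1)}$. Since $d\ge2$,
$$S_n\in\mathcal A_{n-3}^{\sigma(n,N+1)}.$$

In (3.1), apply Lemma 9(c) to $\mathcal JS_n$ and Taylor's formula to $G_n(1,y/\ell)$. We find that $G_n$ is a polynomial in $y/\ell$ plus an element of $\mathcal A_{n-2}^{\sigma(n,N+1)}$.

Every monomial in $y/\ell$ belongs to this class, except for the constant when $n=1$. In that case all the other contributions tend to zero pointwise as $\ell\to\infty$. So the constant equals $\lim_{\ell\to\infty}G_1=0$. This closes the induction. ∎

## 6. Proofs of Theorem 1 and Corollary 2

Fix $\xi\in\mathbb R^d$ and let $f(\lambda)=\xi\cdot D(\lambda)\xi$. The matrix statements follow by polarization.

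### 6.1 Expansion on the positive axis

At $k=0$ the tree term in (4.1) vanishes. Lemma 5 therefore gives, for $m>0$,
$$f(m^2)=\xi\cdot\bar A\xi+\xi\cdot\Phi_1(1;0,m)\xi-\int_1^\infty r^{-d}e^{-r^2m^2}W(r,rm)\,\frac{dr}r,\tag{6.1}$$
where $W(\ell,\mu)=e^{\mu^2}\,\xi\cdot\mathcal LG_2(\ell,(0,\mu))\,\xi$.

By Proposition 10 and Lemma 9(b), $W\in\mathcal A_0^s$ for every $s$. For fixed $y$, $G_2(\ell,y)\to\Phi_2(\infty;0)$, and $G_2$ is bounded. By (3.9), (4.2) and dominated convergence,
$$\lim_{\ell\to\infty}W(\ell,\mu)=2\int_{\mathbb R^d}q\cdot Q_\xi q\;e^{-q\cdot\bar Aq}\,\frac{dq}{(2\pi)^d}=2\,\xi\cdot M\xi.$$

The function $W$ is even in $\mu$, so we may replace each part of its expansion by its even part. For any $s>0$ this gives a finite expansion
$$W(r,\mu)=2\,\xi\cdot M\xi+\sum_{j\ge2}\sum_{l\le j}r^{-j}(\log r)^lW_{jl}(\mu)+R(r,\mu),\qquad R\in\mathcal T^s,\tag{6.2}$$
in which all functions are even in $\mu$. By (5.1), an odd $j$ occurs only if $d$ is odd and $j\ge d$. This is why $j=1$ is absent.

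We insert (6.2) into (6.1) and treat each part.

*The constant.* With $\lambda=m^2$, it contributes
$$-\xi\cdot M\xi\int_1^\infty t^{-d/2-1}e^{-\lambda t}\,dt.$$
By the series for the exponential integral, this is $(\xi\cdot M\xi)\,s_d(\lambda)$ plus an entire function, where
$$s_d(\lambda)=-\Gamma(-\tfrac d2)\lambda^{d/2}\quad(d\text{ odd}),\qquad s_d(\lambda)=\frac{(-\lambda)^{d/2}}{(d/2)!}\log\lambda\quad(d\text{ even}).$$

*The other terms.* Put $a=d+j$ and $F(\mu)=e^{-\mu^2}W_{jl}(\mu)$, an even Schwartz function. The corresponding integral is
$$m^a\int_m^\infty t^{-a}(\log t-\log m)^lF(t)\,\frac{dt}t.$$
The range $t\ge1$ gives $m^a$ times a polynomial in $\log m$. On $[m,1]$, expand $F$ to order $N>a$. Integrate the monomials explicitly, and write $\int_m^1=\int_0^1-\int_0^m$ for the Taylor remainder. Altogether we obtain
$$m^aP(\log m)+(\text{even polynomial in }m)+O(m^N),\qquad\deg P\le l+1\le a-d+1.$$

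*The remainder.* Its contribution is an even function of $m\in\mathbb R$, of class $C^N$ for every integer $N<s$. Indeed, each $m$-derivative costs a factor $r$, and the Gaussian absorbs the polynomial weights. So this contribution is an even polynomial plus $O(m^N)$. The same holds for the smooth even function $\Phi_1(1;0,m)$.

Since $s$ and $N$ are arbitrary, and asymptotic expansions in powers and logarithms are unique,
$$f(\lambda)\sim\xi\cdot\bar A\xi+(\xi\cdot M\xi)s_d(\lambda)+\sum_{i\ge1}c_i\lambda^i+\sum_{a\ge d+2}\lambda^{a/2}\tilde P_a(\log\lambda).\tag{6.3}$$
Here $\deg\tilde P_a\le a-d+1$, and $a$ is even if $d$ is even.

### 6.2 Extension to sectors, and proof of (1.2)

By (1.1), $f$ is holomorphic off $(-\infty,0]$. It is bounded in every sector $|\arg\lambda|\le\vartheta'<\pi$, because $|\lambda+s|\ge cs$ there.

Let $R_N$ be $f$ minus a partial sum of (6.3), chosen so that $R_N=O(\lambda^N)$ on the positive axis. Then $R_N$ is bounded near $0$ in the sector. Fix $\vartheta<\vartheta'$. Apply the two-constants theorem to $z\mapsto R_N(rz)$ on the domain
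$$\{\tfrac12<|z|<2,\ 0<\arg z<\vartheta'\}$$
and on its reflection. On the arc $|z|=1$, $|\arg z|\le\vartheta$, the harmonic measure of $[\frac12,2]$ is at least some $c_0>0$ independent of $N$. Hence
$$|R_N(\lambda)|\le C_N|\lambda|^{c_0N}\qquad\text{for small }|\lambda|\text{ with }|\arg\lambda|\le\vartheta.$$

As $N$ is arbitrary, (6.3) holds uniformly in every such sector. By Cauchy's estimate it may be differentiated term by term. Now apply $1-\lambda\partial_\lambda$, as in (1.1). This annihilates $c_1\lambda$. It maps $s_d(\lambda)$ to $r_d(T)$, up to a multiple of $T^{-d/2}$ when $d\ge4$ is even. This proves (1.2).

### 6.3 Proof of (1.3)

In the conductance model, $D(\lambda)$ is scalar by lattice symmetry. By (6.3), so are $\bar A$ and $M$. It suffices to prove
$$(Q_{e_1})_{11}\ge(\alpha/\beta)^4\operatorname{Var}(a),\qquad a:=a_1(0).$$
We project onto linear functions of the conductances. Related nondegeneracy results are in [BSW, DGO].

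Take $m=0$ and $\psi=e_1\cdot Ve_1$. Apply Cauchy–Schwarz to the sums of $\psi$ and of $a_1$ over large cubes. This gives
$$\Big(\sum_x\operatorname{Cov}(\psi(x),a)\Big)^2\le\operatorname{Var}(a)\sum_x\operatorname{Cov}(\psi(x),\psi(0)).\tag{6.4}$$
By (4.2), the last sum tends to $(Q_{e_1})_{11}$ as $\ell\to\infty$.

Let a superscript $s\in[\alpha,\beta]$ indicate that $a$ has been set to $s$. Put $F^s=e_1\cdot(U^se_1)(0)$. By (2.2),
$$\sum_x(\psi^s-\psi^t)(x)=(s-t)F^sF^t,\qquad F^\alpha=\big(1+(s-\alpha)\chi\big)F^s,$$
where $\chi=e_1\cdot(U^\alpha K)(0,0)\,e_1$.

For any admissible field, $0\le K\le1/\bar a$ and $b\ge\alpha-\bar a$. Therefore
$$0\le UK=K^{1/2}(1+K^{1/2}bK^{1/2})^{-1}K^{1/2}\le1/\alpha.$$
It follows that $1\le1+(s-\alpha)\chi\le\beta/\alpha$.

Also $\mathbb EF^a=1$, since $Ue_1=e_1-KVe_1$ and $\hat K(0)=0$. Hence $\mathbb E(F^\alpha)^2\ge\mathbb E(F^a)^2\ge1$. Let $a'$ be an independent copy of $a$. Since $F^\alpha$ is independent of $(a,a')$,
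$$\sum_x\operatorname{Cov}(\psi(x),a)=\tfrac12\mathbb E\big[(a-a')^2F^aF^{a'}\big]\ge(\alpha/\beta)^2\operatorname{Var}(a).$$
Insert this in (6.4) and let $\ell\to\infty$. Theorem 1 is proved. ∎

### 6.4 Proof of Corollary 2

(a) Each factor preserves constants and the form of the expansion. The operator $2^a\mathsf S-1$ lowers the degree of $P$ in $T^{-a/2}P(\log T)$, and annihilates this term if $P$ is constant. In (1.2), the coefficient of $T^{-a/2}$ has degree at most $a-1$. So all terms with $2\le a\le2N$ are removed.

(b) Let $\mathcal C$ be the union of the rays $\arg\lambda=\pm3\pi/4$, oriented upwards. By (1.1) and Fubini's theorem,
$$C_\xi(t)=\frac1{2\pi i}\int_{\mathcal C}e^{\lambda t}\big(\xi\cdot\mathbb E[A]\xi-f(\lambda)\big)\,d\lambda .$$
Insert (6.3), which holds on $\mathcal C$ by §6.2. A remainder $O(|\lambda|^N)$ near $0$ contributes $O(t^{-N-1})$, and the part of $\mathcal C$ away from $0$ contributes an exponentially small error.

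The terms are evaluated by Hankel's formula
$$\frac1{2\pi i}\int_{\mathcal C}e^{\lambda t}\lambda^z\,d\lambda=\frac{t^{-z-1}}{\Gamma(-z)}$$
and its derivatives in $z$. Integer powers without logarithms contribute zero. For both parities of $d$, the function $-s_d(\lambda)$ contributes $t^{-d/2-1}$. This proves the expansion. The statement about $\nu_\xi$ follows from Karamata's Tauberian theorem. ∎

## 7. Proof of Theorem 3

We remove the tree terms by amputating the external legs, as one does when passing to one-particle irreducible functions in field theory. In this section, saying that a function of $(\ell;w)$ is in $\mathcal U^s$ means that its rescaling is. Such a function satisfies $|\partial_w^\gamma f|\le C\ell^{|\gamma|-s+\varepsilon}$, uniformly in $w$.

*Step 1: the truncated symbol.* On $\mathcal H$, let $P^\perp=1-\mathbb E$ and $K^{(k)}=e^{-ik\cdot x}Ke^{ik\cdot x}$. These operators commute, and $0\le\bar A^{1/2}P^\perp K^{(k)}\bar A^{1/2}\le1$. By the factorization (2.3), the formulas
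$$F=(1+P^\perp K^{(k)}b)^{-1}\xi,\qquad\Sigma(\ell;k,m)\xi=\mathbb E[bF]$$
define a uniformly bounded matrix $\Sigma$.

For $m>0$, the equation defining $B$ gives $(1+P^\perp K^{(k)}_{\infty,m}b)(\xi+\nabla_k\varphi)=\xi$. As in Lemma 5, it follows that
$$\lim_{\ell\to\infty}\Sigma(\ell;k,m)=B(m^2,k)-\bar A.\tag{7.1}$$

Put $Z=1+\hat K\Sigma$. Then $(1+K^{(k)}b)F=Z\xi$. Therefore
$$\Sigma=\Phi_1Z,\qquad Z=(1-\hat K\Phi_1)^{-1}.$$
The matrix $Z$ is bounded, and $Z^{-1}\in\mathcal U^0$ by (2.1) and Lemma 6. Differentiating the inverse shows that $Z\in\mathcal U^0$.

Each of $\hat K,\hat H,\Phi_1$ is the symbol of a real symmetric operator. So each satisfies $X(-k)=\overline{X(k)}=X(k)^T$. In particular,
$$Z^*=(1-\Phi_1\hat K)^{-1},\qquad Z(-k)^T=Z(k)^*.$$

Differentiating $Z=1+\hat K\Sigma$ gives
$$\dot Z=\hat H\Phi_1Z+\hat K\dot\Sigma.\tag{7.2}$$
Differentiating $\Sigma=\Phi_1Z$ then gives $(1-\Phi_1\hat K)\dot\Sigma=(\dot\Phi_1+\Phi_1\hat H\Phi_1)Z$. By (4.1) and Proposition 8,
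$$\dot\Sigma=Z^*\mathcal EZ\in\mathcal U^d.\tag{7.3}$$

*Step 2: the amputated covariance.* Define
$$\Lambda(\mathbf k)[v_1,\dots,v_4]=\Phi_2(\mathbf k)[Z(k_1)v_1,\dots,Z(k_4)v_4].$$
For $n=2$, equation (3.7) has four tree terms, one for each leg. Using $X(-k)^T=X(k)$ on the odd legs, their sum is the form
$$(v_1,\dots,v_4)\mapsto-\sum_{j=1}^4\Phi_2(\mathbf k)[v_1,\dots,\hat H(k_j)\Phi_1(k_j)v_j,\dots,v_4].$$
When we differentiate $\Lambda$, these terms cancel exactly against those produced by $\hat H\Phi_1Z$ in (7.2).

Every remaining term contains either the loop term of $\dot\Phi_2$ or a factor $\hat K\dot\Sigma$. Both are in $\mathcal U^d$, by Proposition 8 and (7.3). All other factors are in $\mathcal U^0$. Hence $\dot\Lambda\in\mathcal U^d$. Integrating from $\ell=1$ gives
$$|\partial_{\mathbf k}^\gamma\Lambda|\le C\ell^{(|\gamma|-d)_++\varepsilon}.\tag{7.4}$$

*Step 3: conclusion.* By (7.3) and the definition of $\mathcal E$,
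$$v^T\dot\Sigma(k)v'=-\sum_{i,j}\int_{[-\pi,\pi]^d}\hat H_{ij}(q)\,\Lambda(-k,q,-q,k)\big[v,\,Z(q)^{-1}e_i,\,Z(-q)^{-1}e_j,\,v'\big]\frac{dq}{(2\pi)^d}.$$
Only $\Lambda$ depends on $k$. Since $Z^{-1}$ is bounded and $\int|\hat H|\,dq\le C\ell^{-d}$, estimate (7.4) yields
$$|\partial_k^\gamma\dot\Sigma|\le C\ell^{-d+(|\gamma|-d)_++\varepsilon}.$$

Thus $\|\dot\Sigma\|_{C^{2d-1}}\le C\ell^{-1+\varepsilon}$ and $\|\dot\Sigma\|_{C^{2d}}\le C\ell^\varepsilon$. By interpolation,
$$\|\dot\Sigma(\ell;\cdot,m)\|_{C^{2d-\eta}}\le C\ell^{-\eta+\varepsilon},\qquad\text{uniformly in }m\in\mathbb R.$$
For $\varepsilon<\eta$, this is integrable against $d\ell/\ell$. Hence $\Sigma(\ell;\cdot,m)$ converges in $C^{2d-\eta}$ as $\ell\to\infty$, uniformly in $m$.

For fixed $\ell$, the map $m\mapsto\Sigma(\ell;\cdot,m)$ is bounded and continuous with values in $C^{2d-\eta}$, because $\Sigma=\Phi_1Z\in\mathcal U^0$. The limit is therefore bounded and continuous in $m$, including at $m=0$. By (7.1), Theorem 3 follows. ∎
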